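# Exponential convergence of hp edge elements for Maxwell's equations in polyhedra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Maxwell's equations in an arbitrary Lipschitz polyhedron with piecewise analytic coefficients and data. We prove that Nédélec elements on anisotropic geometric meshes converge like $\exp(-bN^{1/5})$ in the number $N$ of unknowns. This holds for the time-harmonic problem and for the eigenvalue problem, with no spurious modes. With additional boundary layers, the rate $\exp(-bN^{1/6})$ holds uniformly for the resolvent and for the bounded holomorphic functional calculus. The same method gives exponential convergence for spectral fractional diffusion in polyhedra.

## 1. Introduction

Electromagnetic fields are singular at the edges and corners of conductors and material interfaces. Edge elements of increasing degree on geometric meshes have long been expected to converge exponentially nevertheless. To my knowledge this has not been proved in three dimensions. A proof needs weighted analytic regularity, and it needs stability when the degree and the aspect ratios tend to infinity together.

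**Best previous results.**

- For constant-coefficient elliptic systems that are coercive in $H^1$, Costabel, Dauge and Nicaise [9] proved weighted analytic regularity in polyhedra. Schötzau and Schwab [20] proved the rate $\exp(-bN^{1/5})$ for elliptic problems, following the programme of Babuška and Guo. The Maxwell problem is not coercive in $H^1$.
- For Maxwell's equations in *polygons*, Costabel, Dauge and Schwab [10] proved exponential convergence of a regularized method.
- In polyhedra, Buffa, Costabel and Dauge [7] proved *algebraic* rates and discrete compactness for anisotropic edge elements of fixed degree.
- For growing degree, discrete compactness is known on two-dimensional rectangular $hp$ meshes [5], and on a *fixed* three-dimensional mesh [6].
- The recent analytic theory of Melenk and Wörgötter [17] requires an analytic boundary and disjoint analytic interfaces. It explicitly leaves polyhedra aside.
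- For spectral fractional diffusion, exponential convergence is known in polygons [3]. For the different, integral fractional Laplacian it was recently proved on the cube [2].

**What is new.** Theorems 1–3 give weighted analytic regularity, stability and the rate $\exp(-bN^{1/5})$ for Maxwell's equations in every Lipschitz polyhedron. The topology is arbitrary, and interfaces may meet each other and the boundary. Theorems 4 and 5 give parameter-robust exponential convergence in polyhedra.

**Method.** We follow the plan of Melenk and Rieder [16]: approximate a whole family of resolvent problems in one geometric $hp$ space, then pass to functions of the operator by Riesz–Dunford integrals. They verify the resolvent hypothesis for scalar operators on analytic domains of dimension at most two.

To verify it for Maxwell's equations, we use a group of piecewise projective maps of the polyhedron. The pulled-back resolvent is holomorphic in the group parameter, and this yields the anisotropic estimates at all edges and corners at once. The device combines Angenent's parameter trick [1] with shape holomorphy [15]. Stability comes from a new anisotropic estimate for Gauss–Lobatto interpolation.

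## 2. Setting and results

### 2.1 The problem

Let $\Omega\subset\mathbb R^3$ be a bounded Lipschitz polyhedron with a fixed conforming triangulation $\mathcal K$. A function is *piecewise analytic* if its restriction to each open tetrahedron extends analytically to a neighbourhood of the closed one.

Let $\varepsilon$ and $\nu=\mu^{-1}$ be piecewise analytic complex $3\times3$ matrix fields with uniformly positive definite Hermitian parts. Write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $L^2$ product and norm. On $X=H_0(\operatorname{curl},\Omega)$ put
$$B_z(u,v)=(\nu\operatorname{curl}u,\operatorname{curl}v)+z(\varepsilon u,v),$$
$$\|v\|_z^2=\|\operatorname{curl}v\|^2+\kappa^2\|v\|^2,\qquad \kappa=\max(1,|z|^{1/2}).$$
For piecewise analytic $j$, with no compatibility conditions, we seek $u_z\in X$ such that
$$B_z(u_z,v)=(j,v)\qquad\text{for all }v\in X.\tag{1}$$
The time-harmonic problem is the case $z=-\omega^2$.

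A set $Z\subset\mathbb C$ is *admissible* if $\inf_Z|z|>0$ and the operators $B_z:X\to X'$, $z\in Z$, have uniformly bounded inverses with respect to $\|\cdot\|_z$. Every compact set of nonzero $z$ at which (1) is well posed is admissible.

Constants $C,b>0$, and those in $\lesssim$ and $\approx$, may depend on $\mathcal K$, the coefficients, the data and $Z$. They never depend on $z\in Z$, the degree $p$, or the element.

### 2.2 Coordinates

Let $\beta_n$ be the hat function of the vertex $n$ of $\mathcal K$. In a tetrahedron with vertices $n_0,\dots,n_3$, use the coordinates
$$t_i=\beta_{n_i}/\beta_{n_0},\qquad x=G(t)=\frac{n_0+t_1n_1+t_2n_2+t_3n_3}{1+t_1+t_2+t_3}.$$
The map $G$ takes $(0,\infty)^3$ onto the open tetrahedron and is an analytic diffeomorphism near $[0,2]^3$.

We call $G([0,1]^3)$ a *cube*. It is the part of the tetrahedron where $\beta_{n_0}$ is largest, so each tetrahedron consists of four cubes. Adjacent cubes induce the same coordinates on their common face, up to order.

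Write $\hat u=DG^T(u\circ G)$. In these coordinates (1) keeps its form. The transformed coefficients are analytic near $[0,1]^3$, with positive definite Hermitian parts.

Let $r(t)$ be the largest and $s(t)$ the second largest coordinate of $t$. They are comparable to the distances to the vertices and to the edges of $\mathcal K$. Put
$$\rho_i(t)=\max\{t_i,\ \min(s(t),1/\kappa)\}.$$

**Theorem 1 (regularity).** *Let $Z$ be admissible. There are $q\in(2,3)$ and $\delta,C>0$ such that the following holds for $u=u_z$, $z\in Z$, on every cube. For each $t\in[0,1]^3$ with $s(t)>0$, the field $\hat u|_{(0,1)^3}$ extends holomorphically to*
$$D(t)=\{\zeta\in\mathbb C^3:|\zeta_i-t_i|<\delta\rho_i(t),\ i=1,2,3\},$$
*and*
$$|\hat u|+|\operatorname{curl}\hat u|\le C\,(\rho_1\rho_2\rho_3)(t)^{-1/q}\quad\text{on }D(t).\tag{2}$$

### 2.3 Meshes and spaces

Let $p\ge1$ and $h=2^{-p}$. We mesh $[0,1]^3$ symmetrically in the three coordinates and map the mesh to every cube by $G$.

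The **layer mesh** consists of all products of three of the intervals $[0,h],[h,2h],[2h,4h],\dots,[\frac12,1]$.

The **edge mesh** is built in three steps.

1. Cut the triangle $\{h\le t_2\le t_1\le1\}$ into rectangles and triangles by the lines $t_i=2^{-k}$. Join the barycentre of each piece to the midpoints of its sides. This gives a conforming mesh of convex quadrilaterals.
2. For each quadrilateral, with bilinear parametrization $(g_1,g_2)(x_1,x_2)$, take the element with map $F(x)=(g_1,g_2,x_3g_2)$, $x\in[0,1]^3$. For rectangles, let $g_i$ depend on $x_i$ only. These elements fill $\{t_1\ge t_2\ge t_3,\ t_2\ge h\}$.
3. Add the boxes $I\times[0,h]^2$, where $I$ is a half of some $[2^{-k},2^{1-k}]$ with $1\le k\le p$. Then add all copies of these elements under permutations of the coordinates, and the box $[0,h]^3$.

Neither mesh has hanging nodes. Neighbouring elements parametrize their common face identically, up to a symmetry of the square.

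Each element $K$ is the image of $[0,1]^3$ under $G\circ F_K$, with $F_K$ trilinear. A tilde denotes pull-back by this map, covariant for vector fields. Let $Q_{k,l,m}$ be the polynomials of degrees at most $k,l,m$ in the three variables, and set
$$\mathcal N_p=Q_{p-1,p,p}\times Q_{p,p-1,p}\times Q_{p,p,p-1}.$$
The Lagrange and Nédélec spaces are
$$S_p=\{\varphi\in H^1_0:\tilde\varphi\in Q_{p,p,p}\text{ for all }K\},\qquad V_p=\{v\in X:\tilde v\in\mathcal N_p\text{ for all }K\}.$$
Then $\nabla S_p\subset V_p$. The dimension $N$ of either space satisfies $N\approx p^5$ on the edge mesh and $N\approx p^6$ on the layer mesh. Let $u_{z,p}\in V_p$ denote the Galerkin solution of (1).

### 2.4 Convergence theorems

**Theorem 2 (time-harmonic problem).** *Use the edge mesh, and let $Z$ be compact and admissible. For all large $p$ and all $z\in Z$, the Galerkin solution exists, is unique, and satisfies*
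$$\|u_z-u_{z,p}\|_X\le C\inf_{v\in V_p}\|u_z-v\|_X\le C\exp(-bN^{1/5}).$$

In the next three theorems $\varepsilon$ and $\nu$ are Hermitian. Let $A$ and $A_p$ be the self-adjoint operators defined by $B_0$ on $X$ and on $V_p$, with respect to $(\varepsilon\cdot,\cdot)$. Let $P_p$ be the corresponding orthogonal projection onto $V_p$.

The spectrum of $A$ consists of $0$ and eigenvalues $0<\lambda_1\le\lambda_2\le\dots\to\infty$; see [6]. Let $\lambda_{1,p}\le\lambda_{2,p}\le\dots$ list *all* positive eigenvalues of $A_p$, with multiplicity.

**Theorem 3 (eigenvalues).** *Use the edge mesh and fix $k$. For large $p$,*
$$|\lambda_{k,p}-\lambda_k|\le C\exp(-2bN^{1/5}).$$
*Every normalized eigenfunction for $\lambda_{k,p}$ lies within $X$-distance $C\exp(-bN^{1/5})$ of the eigenspace of $\lambda_k$. The constants may depend on $k$.*

**Theorem 4 (all scales).** *Use the layer mesh. Let $f$ be piecewise analytic and $j=\varepsilon f$. Let $\Sigma$ be the closed sector $|\arg(\lambda+1)|\le\theta$, where $0<\theta<\pi/2$.*

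*(a) For all $z$ with $-z\notin\operatorname{int}\Sigma$,*
$$\|u_z-u_{z,p}\|_z\le C\kappa^{-1}\exp(-bN^{1/6}).$$

*(b) For every bounded continuous $g$ on $\Sigma$ that is holomorphic in the interior,*
$$\|g(A)f-g(A_p)P_pf\|\le C\sup_\Sigma|g|\,\exp(-bN^{1/6}).$$

Take $\varepsilon$ to be a conductivity. Then (a), with $z=i\omega$, covers the skin effect uniformly in $\omega\ge1$. Part (b), with $g(\lambda)=e^{-\tau\lambda}$, covers the eddy-current evolution uniformly in $0\le\tau\le T$, for incompatible initial data.

**Theorem 5 (fractional diffusion).** *Let $L=-\operatorname{div}\varepsilon\nabla$ with Dirichlet conditions, and let $L_p$ be its Galerkin version in $S_p$ on the layer mesh. Let $f$ be piecewise analytic, with $L^2$ projection $f_p\in S_p$. For $0<\sigma<1$,*
$$\|L^{-\sigma}f-L_p^{-\sigma}f_p\|_{[L^2,H^1_0]_\sigma}\le C\exp(-bN^{1/6}).$$

These results concern the meshes above, with exact integration. I do not claim that the exponents are optimal, and the constants in Theorem 2 are not explicit in the frequency.

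## 3. Tools

We use the following known facts.

**(T1) Regular decomposition** [13]. Every $u\in H(\operatorname{curl})$ can be written as $u=w+\nabla\varphi$, where $(w,\varphi)\in (H^1)^3\times H^1$ depends linearly and boundedly on $u$. On $X$ there is such a decomposition with $\varphi\in H^1_0$.

**(T2) Gradient projections** [12]. The $L^2$-orthogonal projections onto $\nabla H^1_0$ and $\nabla H^1$ are bounded on $L^{q_0}(\Omega)^3$ for some $q_0>2$.

**(T3) Linear Cauchy–Kovalevskaya theorem** [14, §9.4]. Consider
$$\partial_3U=A_1\partial_1U+A_2\partial_2U+A_0U+F.$$
Suppose the $A_i$ are holomorphic and bounded by $M$ on the polydisc of radius $\delta_1$ about $0$. Suppose $F$ and the Cauchy data on $y_3=0$ are bounded and holomorphic there. Then the unique analytic solution is holomorphic on a polydisc of radius $\delta_2$, where it is bounded by $C(\sup|F|+\sup|\text{data}|)$. The constants $\delta_2$ and $C$ depend only on $\delta_1$, $M$ and the size of the system.

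**(T4) Gauss–Lobatto interpolation** [4]. Let $\mathcal I$ interpolate at the Gauss–Lobatto nodes $0=\gamma_0<\dots<\gamma_p=1$. Its Lagrange basis functions are bounded by $1$, so Markov's inequality gives $\gamma_1\ge1/(2p^2)$. For each fixed $\sigma>1/2$,
$$\|\mathcal Ig\|_{H^1}\lesssim\|g\|_{H^1},\qquad\|g-\mathcal Ig\|_{H^1}\lesssim p^{-1}\|g\|_{H^2},\qquad\|g-\mathcal Ig\|\lesssim p^{-\sigma}\|g\|_{H^\sigma}.$$

The next lemma is Meyers' argument [18].

**Lemma 6.** *Let $m$ be a measurable matrix field with $|m|\le C_0$ and Hermitian part at least $c_0>0$. There are $q\in(2,3)$ and $C$, depending only on $\Omega,c_0,C_0$, such that*
$$\|u\|_{L^q}\le C(\|u\|_{H(\operatorname{curl})}+\|F\|_{L^q})$$
*in each of the following cases:*

- *$u\in X$ and $mu-F\perp\nabla H^1_0$;*
- *$u\in H(\operatorname{curl})$ and $mu-F\perp\nabla H^1$.*

*Proof.* Write $u=w+\nabla\varphi$ by (T1), so that $w\in L^6$. Let $P$ be the relevant projection from (T2). For small $\tau>0$ we have $k:=\|1-\tau m\|_\infty<1$, and
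$$\nabla\varphi=P\big[(1-\tau m)\nabla\varphi+\tau(F-mw)\big].$$
By Riesz–Thorin, $k\|P\|_{L^q\to L^q}<1$ for $q>2$ close to $2$. The Neumann series therefore converges in both $L^2$ and $L^q$. ∎

## 4. Proof of Theorem 1

**Step 1: a holomorphic family of problems.** For a vector $a=(a_n)$ indexed by the vertices, define
$$\Phi_a(x)=\frac{\sum_ne^{a_n}\beta_n(x)\,n}{\sum_ne^{a_n}\beta_n(x)}.$$
For real $a$ this is a bi-Lipschitz map of $\overline\Omega$ onto itself, with inverse $\Phi_{-a}$. It preserves every simplex of $\mathcal K$.

Covariant pull-back by $\Phi_a$ is an automorphism of $X$. Put $J_a=\det D\Phi_a$. By change of variables, $u^a=D\Phi_a^T(u_z\circ\Phi_a)$ solves (1) with
$$\varepsilon_a=J_aD\Phi_a^{-1}(\varepsilon\circ\Phi_a)D\Phi_a^{-T},\qquad
\nu_a=J_a^{-1}D\Phi_a^T(\nu\circ\Phi_a)D\Phi_a,\qquad
j_a=J_aD\Phi_a^{-1}(j\circ\Phi_a).$$

On each tetrahedron these formulas also make sense for small complex $a$. They define holomorphic functions of $a$ with values in $L^\infty(\Omega)$. The corresponding form differs from $B_z$ by at most $C|a|\,\|u\|_z\|v\|_z$.

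By admissibility and a Neumann series, $a\mapsto u^a\in X$ extends holomorphically to a polydisc independent of $z$. There $\|u^a\|_z\lesssim\kappa^{-1}$. Shrinking the polydisc, we may assume that the Hermitian parts of $\varepsilon_a$ and $\nu_a^{-1}$ remain uniformly positive.

Testing with gradients gives $\varepsilon_au^a-j_a/z\perp\nabla H_0^1$. Hence $\|u^a\|_{L^q}\lesssim\kappa^{-1}$ by Lemma 6.

The field $v^a=\nu_a\operatorname{curl}u^a$ has curl equal to $j_a-z\varepsilon_au^a$, so it is uniformly bounded in $H(\operatorname{curl})$. Also $\nu_a^{-1}v^a\perp\nabla H^1$, because $u^a\in X$. Lemma 6 applies again, and we obtain
$$\|\kappa u^a\|_{L^q}+\|\operatorname{curl}u^a\|_{L^q}\lesssim1.\tag{3}$$

**Step 2: analyticity in logarithmic coordinates.** Fix a cube. Take $a_{n_i}=a_i$ for $i=1,2,3$, and set all other entries of $a$ to zero. In the coordinates $t$, the map $\Phi_a$ is then
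$$t\mapsto e^at:=(e^{a_1}t_1,e^{a_2}t_2,e^{a_3}t_3).$$

Let $g$ be a component of $\kappa\hat u$ or of $\operatorname{curl}\hat u$. Up to a factor $e^{a_i}$ or $e^{a_i+a_k}$, the function $g(e^at)$ is the corresponding component for $u^a$. Cauchy's formula at $a=0$ and (3) give, for the distributional derivatives,
$$\|(t\partial_t)^\alpha g\|_{L^q((0,2)^3)}\le C^{|\alpha|+1}\alpha!.$$

For $t\in(0,1]^3$, the box $\prod_i(t_i/2,2t_i)$ has fixed size in logarithmic coordinates. The Jacobian of this change of variables is comparable to $t_1t_2t_3$. The embedding $W^{2,q}\subset C^0$ therefore bounds the logarithmic derivatives on the box by $C^{|\alpha|+1}\alpha!\,(t_1t_2t_3)^{-1/q}$.

Summing the Taylor series gives a fixed $\delta_1>0$ and a holomorphic extension with
$$|g(\zeta)|\lesssim(t_1t_2t_3)^{-1/q}\qquad\text{for }|\zeta_i-t_i|<\delta_1t_i.\tag{4}$$

**Step 3: continuation across faces.** Assume $t_1\ge t_2\ge t_3$ and put $\ell=\min(t_2,1/\kappa)$. Then $\rho=(t_1,t_2,\max(t_3,\ell))$.

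Let $E=\kappa\hat u$ and $H=\hat\nu\operatorname{curl}\hat u$, where $\hat\varepsilon,\hat\nu,\hat\jmath$ are the transformed coefficients and data. With $\hat\mu=\hat\nu^{-1}$,
$$\operatorname{curl}E=\kappa\hat\mu H,\qquad\operatorname{curl}H=\hat\jmath-\tfrac z\kappa\hat\varepsilon E,$$
$$\operatorname{div}\hat\varepsilon E=\tfrac\kappa z\operatorname{div}\hat\jmath,\qquad\operatorname{div}\hat\mu H=0.$$
The curl equations determine $\partial_3$ of the first two components of $E$ and $H$. Since $\hat\varepsilon_{33}$ and $\hat\mu_{33}$ do not vanish, the divergence equations determine $\partial_3$ of the third components. Thus $U=(E,H)$ satisfies
$$\partial_3U=A_1\partial_1U+A_2\partial_2U+\kappa A_0U+F.\tag{5}$$
Here the $A_i$ and $F$ are holomorphic and uniformly bounded on a fixed complex neighbourhood of $[0,1]^3$.

For $c\in(0,1)$, substitute
$$\zeta=(t_1+t_1y_1,\ t_2+t_2y_2,\ c\ell+\ell y_3).$$
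The four terms on the right of (5) acquire the factors $\ell/t_1$, $\ell/t_2$, $\ell$ and $\ell$. Since $\ell\kappa\le1$, all coefficients are bounded independently of $t$, $z$ and $c$. After decreasing $\delta_1$, (T3) gives a radius $\delta_2<1$ that is also independent of these. Now fix $c=\delta_2/2$.

By (4), the Cauchy data on $y_3=0$ are $O((t_1t_2\ell)^{-1/q})$. The solution from (T3) obeys the same bound for $|y_i|<\delta_2$. By uniqueness and analytic continuation, it equals $U$ at the real points with $\zeta_3>0$.

If $t_3\le c\ell$, this polydisc contains $D(t)$ whenever $\delta\le\delta_2/2$, and (2) follows. If $t_3>c\ell$, then $\rho_3\approx t_3$, and (2) follows from (4). ∎

## 5. Approximation

### 5.1 Element geometry

Assign sizes $h_1,h_2,h_3$ to each element. For a box they are its side lengths. For an element from step 2 of the edge mesh, take $h_1=\min_Kt_1$ and $h_2=h_3=\min_Kt_2$. Permuted copies have permuted maps and sizes.

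Each quadrilateral in the construction is a rectangle or a dilate of one of three fixed quadrilaterals. Direct differentiation therefore gives
$$DF_K=M_K\operatorname{diag}(h_1,h_2,h_3).$$
Here $M_K$ is a polynomial matrix of bounded degree with bounded coefficients, and $M_K^{-1}$ is bounded on $[0,1]^3$. Moreover, the $i$th component of $F_K$ has gradient $O(h_i)$ on bounded subsets of $\mathbb C^3$.

Consequently $|K|\approx h_1h_2h_3$. With $h_i^*=h_1h_2h_3/h_i$,
$$\|v\|_{L^2(K)}\approx|K|^{1/2}\sum_i\frac{\|\tilde v_i\|}{h_i},\qquad
\|\operatorname{curl}v\|_{L^2(K)}\approx|K|^{1/2}\sum_i\frac{\|(\operatorname{curl}\tilde v)_i\|}{h_i^*},\tag{6}$$
and
$$\|\tilde w_i\|_{H^1}\lesssim h_i|K|^{-1/2}\|w\|_{H^1(K)}.\tag{7}$$

### 5.2 Degrees of freedom

We use integrals over small edges, as in [11]. The operator $\mathcal Hg=(\mathcal I\int_0^xg)'$ projects onto polynomials of degree $p-1$. It preserves the integrals over the intervals $[\gamma_{m-1},\gamma_m]$, and $(\mathcal Ig)'=\mathcal Hg'$.

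Let $\Pi^1$ act on the $i$th component of a field by $\mathcal H$ in $x_i$ and by $\mathcal I$ in the other variables. Define $\Pi^2$ with the two roles exchanged. Then $\operatorname{curl}\Pi^1=\Pi^2\operatorname{curl}$. By (T4) and Markov's inequality, these projections and their basis functions are bounded by $Cp^C$ in the maximum norm.

The Gauss–Lobatto grid divides each element into $p^3$ small cells, and these form a conforming cell complex. A field $v\in V_p$ is uniquely determined by its integrals $c(e)$ over the oriented small edges. These numbers are arbitrary, except that they vanish on $\partial\Omega$. The flux of $\operatorname{curl}v$ through a small face $f$ is the circulation $c(\partial f)$.

Suppose that in $K$ we have $|c(e)|\le mh_i$ for edges in direction $i$, and $|c(\partial f)|\le mh_i^*$ for faces transverse to direction $i$. Then (6) gives
$$\|v\|_{H(\operatorname{curl},K)}\lesssim p^Cm|K|^{1/2}.\tag{8}$$

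### 5.3 The interpolant

**Proposition 7.** *Let $u\in X$ satisfy the conclusion of Theorem 1. Use either the edge mesh with $\kappa\lesssim1$, or the layer mesh with $\kappa\le2^p$. Then there is $\Pi u\in V_p$ with*
$$\|u-\Pi u\|_X\lesssim e^{-bp}.$$
*If $\operatorname{curl}u=0$, then $\operatorname{curl}\Pi u=0$.*

*Proof.* Call a small edge a *spoke* if it contains a vertex of $\mathcal K$. We set $c(e)=\int_eu$ on all other small edges. On spokes this integral need not converge, so we define $c$ there separately.

**Step 1: traces.** Away from the edges of $\mathcal K$, the field is analytic up to the boundary of each cube. Its tangential traces agree across faces and vanish on $\partial\Omega$. The same holds for the normal traces of its curl.

In the region $s\le h$, the hypotheses on $\kappa$ and (2) give
$$|\hat u|+|\operatorname{curl}\hat u|\lesssim r^{-1/q}s^{-2/q}.\tag{9}$$
Suppose $t_1=r$. Cauchy's estimate bounds $\partial_1\hat u$ by $t_1^{-1}$ times the right side of (9). For $i=2,3$, the difference $\partial_i\hat u_1-\partial_1\hat u_i$ is a component of the curl, up to sign. Hence
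$$|\partial_2\hat u_1|+|\partial_3\hat u_1|\lesssim t_1^{-1-1/q}s^{-2/q}.$$
Since $2/q<1$, the component $\hat u_1$ extends continuously to the axis $\{t_2=t_3=0,\ t_1>0\}$. Integrating along rays in the $(t_2,t_3)$-plane gives
$$|\hat u_1(t)|\lesssim t_1^{-1/q}\tau^{-2/q}\qquad\text{if }t_2,t_3\le\tau:=\min(t_1,h).\tag{10}$$

The limit on the axis can be taken within a shared face. It is therefore the same for all cubes around an edge of $\mathcal K$, and it is zero on boundary edges. By (9), the other two components are integrable along segments that meet the axis transversally. Thus $c(e)$ is well defined off the spokes and vanishes on $\partial\Omega$.

By (9), the flux of $\operatorname{curl}u$ through every small face converges absolutely. Remove the set $\{s<\tau\}$, apply the theorems of Stokes and Gauss, and let $\tau\to0$. Integrals along an axis converge by the continuity just proved. The remaining extra boundary terms are $O(\tau^{1-2/q})$. We conclude that:

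- $c(\partial f)=\operatorname{flux}(f)$ for every small face containing no vertex of $\mathcal K$;
- the total flux out of every small cell is zero.

**Step 2: bounds near edges.** Call $K$ *singular* if it lies in $\{s\le h\}$. Up to permutation, it is then $[0,h]^3$, or $I\times[0,h]^2$ with $t_1\ge h$ and $t_1\approx|I|$ on $I$. We claim that, for non-spoke edges and for all faces of such an element,
$$|c(e)|\lesssim p^3h_i|K|^{-1/q},\qquad|\operatorname{flux}(f)|\lesssim h_i^*|K|^{-1/q}.\tag{11}$$

The flux bound follows by integrating (9). For an edge in direction $i$, use (10) where $t_i$ is the largest coordinate. Elsewhere use (9) with $s\ge t_i$. In $I\times[0,h]^2$ we have $r\approx|I|$. In $[0,h]^3$, a non-spoke edge lies in $\{r\ge h/(2p^2)\}$, which costs at most a factor $Cp^{6/q}\le Cp^3$. This proves (11).

**Step 3: spokes.** Provisionally set $c=0$ on the spokes, and put
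$$d(f)=\operatorname{flux}(f)-c(\partial f).$$
Fix a vertex $n$ of $\mathcal K$. The spokes, small faces and small cells containing $n$ correspond to the vertices, edges and triangles of the link of $n$. By Step 1, $d$ is a $1$-cocycle on this link.

The link is a sphere or a disc, so $d$ is the coboundary of a function on the spokes. If $n\in\partial\Omega$, then $d$ vanishes on the boundary circle of the link, and we normalize the function to vanish there. Otherwise we normalize it to vanish on one spoke.

Use this function as $c$ on the spokes. Now $c(\partial f)=\operatorname{flux}(f)$ for *all* small faces. The link is a fixed finite complex, so (11) also holds on the spokes.

Let $\Pi u\in V_p$ have the degrees of freedom $c$. It is curl-free if $u$ is.

**Step 4: the error.** On a singular element, (8), (9) and (11) give
$$\|u\|_{H(\operatorname{curl},K)}+\|\Pi u\|_{H(\operatorname{curl},K)}\lesssim p^C|K|^{1/2-1/q}\lesssim p^Ch^{1-2/q}.$$

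On every other element, $s\ge h$, and the hypotheses on $\kappa$ give $\rho_i\gtrsim h_i$. By (2) and §5.1, the functions $\tilde u_i/h_i$ and $(\operatorname{curl}\tilde u)_i/h_i^*$ are holomorphic on a fixed complex neighbourhood of $[0,1]^3$. There they are $O(|K|^{-1/q})$.

On such an element the pull-back of $\Pi u$ is $\Pi^1\tilde u$, with curl $\Pi^2\operatorname{curl}\tilde u$. Bernstein's theorem on polynomial approximation of analytic functions and (6) yield
$$\|u-\Pi u\|_{H(\operatorname{curl},K)}\lesssim p^Ce^{-bp}|K|^{1/2-1/q}.$$
Sum over the $O(p^3)$ elements and decrease $b$. ∎

## 6. Discrete compactness

Let $\mathbf I=\mathcal I_1\mathcal I_2\mathcal I_3$ be tensor-product interpolation on $[0,1]^3$. The point of the next lemma is that one component of $w$ is absent from the right side.

**Lemma 8.** *Suppose $\nabla\varphi=v-w$ on $(0,1)^3$, where $v\in\mathcal N_p$ and $w\in (H^1)^3$. Then, for any $i\ne k$,*
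$$\|\partial_i(\varphi-\mathbf I\varphi)\|\lesssim p^{-1/2}\big(\|w_i\|_{H^1}+\|w_k\|_{H^1}\big).$$

*Proof.* Note that $\varphi\in H^2\subset C^0$. Take $i=1$ and $k=2$, and put $W=\|w_1\|_{H^1}+\|w_2\|_{H^1}$.

A bar denotes the mean in $x_1$. Let $\mathcal J$ be the antiderivative in $x_1$ with mean zero, and put $\psi=\mathcal Jw_1$. Then
$$\varphi=\bar\varphi+\mathcal Jv_1-\psi.$$
The first term is independent of $x_1$, and the second lies in $Q_{p,p,p}$. Hence $\psi\in H^2$, and it suffices to estimate $\partial_1(\psi-\mathbf I\psi)$.

The function $g=\partial_2w_1-\partial_1w_2=\partial_2v_1-\partial_1v_2$ lies in $Q_{p-1,p-1,p}$, and $\|g\|\le W$. Moreover,
$$\partial_2\psi=\mathcal Jg+w_2-\bar w_2.$$
The $L^2$ Markov inequality therefore gives
$$\|\psi\|_{H^1}+\|\partial_1\psi\|_{H^1}+p^{-2}\|\partial_2\psi\|_{H^1}\lesssim W.\tag{12}$$

Denote the left side of (12) by $W'$. We show that $\|\partial_1(\psi-\mathbf I\psi)\|\lesssim p^{-1/2}W'$ for every $\psi\in H^2$. By density we may assume that $\psi$ is smooth.

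With $\mathcal E_m=1-\mathcal I_m$,
$$1-\mathbf I=\mathcal E_1+\mathcal I_1\mathcal E_2+\mathcal I_1\mathcal E_3-\mathcal I_1\mathcal E_2\mathcal E_3.$$
Applying (T4) one variable at a time, the first three terms contribute $O(p^{-1}W')$.

For the last term, put $\eta=1/52$. The map $g\mapsto(\mathcal Ig)'$ into $L^2$ has norm $O(1)$ on $H^1$. It has norm $O(p^3)$ on $H^{3/4}\subset C^0$. By interpolation, it has norm $O(p^{24\eta})$ on $H^{1-2\eta}$. Taking Hilbert tensor products and using (T4),
$$\|\partial_1\mathcal I_1\mathcal E_2\mathcal E_3\psi\|\lesssim p^{-1+22\eta}\,\|\psi\|_{H^{1-2\eta}\otimes H^{1/2+\eta}\otimes H^{1/2+\eta}}.$$

Extend $\psi$ to $\mathbb R^3$ by applying, in each variable, an extension operator bounded on $L^2$, $H^1$ and $H^2$. This increases $W'$ by at most a constant factor. With $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$, the Fourier weights satisfy
$$\langle\xi_1\rangle^{1-2\eta}\langle\xi_2\rangle^{1/2+\eta}\langle\xi_3\rangle^{1/2+\eta}
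\le\langle\xi\rangle\langle\xi_1\rangle^{1-2\eta}\langle\xi_2\rangle^{2\eta}
\le p^{4\eta}\langle\xi\rangle\big(\langle\xi_1\rangle+p^{-2}\langle\xi_2\rangle\big).$$
The tensor norm is thus $O(p^{4\eta}W')$. The last term contributes $O(p^{-1+26\eta}W')=O(p^{-1/2}W')$. ∎

**Proposition 9.** *Use the edge mesh. Suppose $v_p\in V_p$ and $v_p\rightharpoonup0$ in $X$ along a sequence $p\to\infty$. Then there are $\varphi_p\in S_p$ with $\|v_p-\nabla\varphi_p\|\to0$.*

*Proof.* Write $v_p=w^p+\nabla\varphi^p$ by (T1). Then $w^p\rightharpoonup0$ in $H^1$, so $w^p\to0$ in $L^2$.

The function $\varphi^p\in H^1_0$ is $H^2$ on each element, hence continuous on $\overline\Omega$. Let $\varphi_p\in S_p$ be its elementwise interpolant.

In every element of the edge mesh, the two smallest sizes $h_i$ are comparable. So for each $i$ there is $k\ne i$ with $h_k\lesssim h_i$. Using this $k$ in Lemma 8, together with (6) and (7), we get
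$$\|\nabla(\varphi^p-\varphi_p)\|_{L^2(K)}\lesssim p^{-1/2}\|w^p\|_{H^1(K)}.$$
Squaring and summing gives
$$\|v_p-\nabla\varphi_p\|\le\|w^p\|+Cp^{-1/2}\|w^p\|_{H^1}\to0.\qquad∎$$

## 7. Proofs of Theorems 2 and 3

The passage from discrete compactness to convergence follows a known pattern [6, 8]. We give the details.

The form $B_1$ is coercive, and polynomial fields are dense in $X'$. Hence the solutions $u_1$ with polynomial $j$ are dense in $X$. Theorem 1 and Proposition 7 then imply
$$\operatorname{dist}_X(v,V_p)\to0\qquad\text{for every }v\in X.\tag{13}$$

**Proof of Theorem 2.** By Theorem 1 and Proposition 7, it suffices to prove a discrete inf-sup condition that is uniform in $z\in Z$ and in large $p$.

Suppose this fails. Then along a sequence $p\to\infty$ there are $z_p\to z\in Z$ and $v_p\in V_p$ such that $\|v_p\|_X=1$ and the norm of $B_{z_p}(v_p,\cdot)$ on $V_p$ tends to zero.

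By (13), every weak limit point $v$ satisfies $B_z(v,\cdot)=0$. Thus $v_p\rightharpoonup0$. Take $\varphi_p$ from Proposition 9. The fields $\nabla\varphi_p\in V_p$ are bounded in $X$, so
$$(\varepsilon v_p,v_p)=z_p^{-1}B_{z_p}(v_p,\nabla\varphi_p)+o(1)\to0.$$
Hence $\|v_p\|\to0$. Testing with $v_p$ now gives $\|\operatorname{curl}v_p\|\to0$, a contradiction. ∎

**Proof of Theorem 3.** Fix $\Lambda>\lambda_k$ outside the spectrum of $A$. Surround each spectral point $\lambda\in[0,\Lambda)$ by a small closed disc. Choose these discs disjoint and contained in $\{\operatorname{Re}\lambda<\Lambda\}$.

Let $E^\lambda$ and $E^\lambda_p$ be the spectral projections of $A$ and $A_p$ for the disc around $\lambda$. For a polynomial field $f$, take $j=\varepsilon f$. Then
$$E^\lambda f=\frac1{2\pi i}\oint u_z\,dz,\qquad E_p^\lambda P_pf=\frac1{2\pi i}\oint u_{z,p}\,dz,$$
where $-z$ runs over the boundary of the disc. This contour is compact and admissible. For large $p$, Theorem 2 justifies the second formula and gives
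$$\|E^\lambda f-E^\lambda_pP_pf\|_X\le C_fe^{-bp}.\tag{14}$$

*Lower bound on multiplicities.* Let $\lambda>0$ have multiplicity $m$. The fields $E^\lambda f$ are dense in the finite-dimensional eigenspace, so $m$ of them form a basis. By (14), the disc contains at least $m$ discrete eigenvalues for large $p$.

*The kernel.* The fields $E^0f$ are dense in $\ker A$. They satisfy the conclusion of Theorem 1: the Riemann sums of the contour integral do so uniformly, and Montel's theorem applies. By Proposition 7, every element of $\ker A$ is therefore a limit of curl-free fields from $V_p$.

*Upper bound.* Let $v_p$ be normalized discrete eigenfunctions with eigenvalues in $(0,\Lambda)$. Pass to a subsequence with $v_p\rightharpoonup v$ in $X$ and with convergent eigenvalues. By (13), choose $y_p\in V_p$ with $y_p\to v$ in $X$.

By Proposition 9, $v_p-y_p$ is within $o(1)$ of $\nabla S_p$ in $L^2$. Since $v_p$ is $\varepsilon$-orthogonal to $\nabla S_p$, we have $(\varepsilon v_p,v_p-y_p)\to0$. Weak convergence gives $(\varepsilon y_p,v_p-y_p)\to0$. Thus $v_p\to v$ in $L^2$.

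By (13), $v$ is an eigenfunction with eigenvalue in $[0,\Lambda]$. Each $v_p$ is $\varepsilon$-orthogonal to all discrete curl-free fields, so $v$ is $\varepsilon$-orthogonal to $\ker A$. Its eigenvalue therefore lies in $(0,\Lambda)$.

Apply this argument to orthonormal families. For large $p$, it shows that $A_p$ has no more eigenvalues in $(0,\Lambda)$ than $A$ does.

*Rates.* Each disc around a positive eigenvalue thus contains exactly the right number of discrete eigenvalues, and there are no others in $(0,\Lambda)$. Apply (14) to a basis of the eigenspace of $\lambda_k$. It follows that each normalized eigenfunction $v_p$ for $\lambda_{k,p}$ is within $Ce^{-bp}$ in $X$ of some $v$ in that eigenspace. Finally,
$$|\lambda_{k,p}-\lambda_k|=|B_{-\lambda_k}(v-v_p,v-v_p)|\lesssim e^{-2bp}.\qquad∎$$

## 8. Proofs of Theorems 4 and 5

**Proof of Theorem 4(a).** The parameters in question satisfy $|z|\ge\sin\theta$ and $|\arg z|\le\pi-\theta$. Hence $|B_z(v,v)|\gtrsim\|v\|_z^2$. So they form an admissible set, and the Galerkin method is uniformly quasi-optimal in $\|\cdot\|_z$. Write $d_z(v)$ for the distance from $v$ to $V_p$ in this norm.

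Let $b_0\le1$ be a rate from Proposition 7, and put $R=2e^{b_0p/2}\le4^p$. For $|z|\le R$, that proposition gives
$$d_z(u_z)\lesssim\kappa R^{-2}\le\kappa^{-1}R^{-1}.\tag{15}$$

Now let $|z|\ge R$. Define
$$f_R=f\cdot\min\{1,\ R^{1/2}\operatorname{dist}(\cdot,\text{faces of }\mathcal K)\}\in X.$$
Then $\|f-f_R\|\lesssim R^{-1/4}$ and $\|\operatorname{curl}f_R\|\lesssim R^{1/4}$. The identity
$$B_z(zu_z-f_R,v)=z(\varepsilon(f-f_R),v)-(\nu\operatorname{curl}f_R,\operatorname{curl}v)$$
gives
$$\|zu_z-f_R\|_z\lesssim\kappa R^{-1/4}.\tag{16}$$
Also $\|\cdot\|_z\le\kappa R^{-1/2}\|\cdot\|_R$. Using (16) at $z$ and at $R$, and (15) at $R$, we obtain
$$d_z(zu_z)\le\|zu_z-f_R\|_z+\kappa R^{-1/2}\big(\|f_R-Ru_R\|_R+d_R(Ru_R)\big)\lesssim\kappa R^{-1/4}.$$
Divide by $|z|=\kappa^2$. In both ranges of $z$ we have shown that
$$\|u_z-u_{z,p}\|_z\lesssim\kappa^{-1}R^{-1/4}.\tag{17}$$
This proves (a). ∎

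**Proof of Theorem 4(b).** Assume $|g|\le1$. Split $g=g_1+g_2$, where $g_1(\lambda)=g(\lambda)R/(R+\lambda)$. The Riesz–Dunford integral over $\partial\Sigma$ and (17) give
$$\|g_1(A)f-g_1(A_p)P_pf\|\lesssim R^{-1/4}\int_{\partial\Sigma}\frac{R}{R+|\lambda|}\,\frac{|d\lambda|}{|\lambda|}\lesssim R^{-1/4}\log R.$$
For the other part,
$$g_2(A)f=g(A)(f-Ru_R),\qquad g_2(A_p)P_pf=g(A_p)P_p(f-Ru_{R,p}).$$
By the spectral theorem, (16) and (17), both terms are $O(R^{-1/4})$ in $L^2$. ∎

**Proof of Theorem 5.** For $z\ge0$, let $\varphi_z=(z+L)^{-1}f$, and let $\varphi_{z,p}\in S_p$ be its Galerkin approximation. Use the norm $\|\varphi\|_z^2=\|\nabla\varphi\|^2+\kappa^2\|\varphi\|^2$. The problem is uniformly coercive in this norm.

*Regularity.* The function $\varphi^a=\varphi_z\circ\Phi_a$ solves
$$-\operatorname{div}\varepsilon_a\nabla\varphi^a+zJ_a\varphi^a=J_a\,(f\circ\Phi_a).$$
As in §4, it extends holomorphically in $a$, with $\|\varphi^a\|_z\lesssim\kappa^{-1}$. Thus $\kappa\varphi^a$ is bounded in $L^6$.

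Also $\operatorname{div}\varepsilon_a\nabla\varphi^a$ is bounded in $L^2$. By the Newton potential, it is the divergence of a field bounded in $L^6$. Lemma 6 therefore bounds $\nabla\varphi^a$ in $L^q$.

With $\hat\varphi=\varphi_z\circ G$, the vector $U=(\kappa\hat\varphi,\nabla\hat\varphi)$ satisfies a system of the form (5). Steps 2 and 3 of §4 apply unchanged. Hence $\nabla\varphi_z$ satisfies the conclusion of Theorem 1, uniformly in $z\ge0$.

*Approximation.* Let $\kappa\le2^p$. By (9), $\varphi_z$ is continuous away from the vertices of $\mathcal K$. On non-spoke edges, the degrees of freedom of $\Pi\nabla\varphi_z$ are the differences of its endpoint values.

Orient the spokes at a vertex $n$ outwards. All circulations vanish and the link is connected, so the number
$$\varphi_z(\text{outer endpoint of }e)-c(e)$$
is the same for all spokes $e$ at $n$. It is zero if $n\in\partial\Omega$. Take it as the nodal value at $n$, and use the values of $\varphi_z$ at all other nodes. This shows that $\Pi\nabla\varphi_z\in\nabla S_p$.

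Proposition 7 and Poincaré's inequality give $\operatorname{dist}_{H^1}(\varphi_z,S_p)\lesssim e^{-bp}$. The proof of Theorem 4(a), with the gradient in place of the curl, now yields
$$\|\varphi_z-\varphi_{z,p}\|_z\lesssim\kappa^{-1}e^{-bp}\qquad\text{for all }z\ge0.$$

*Conclusion.* By interpolation, the error in $[L^2,H^1_0]_\sigma$ is $O(\kappa^{\sigma-2}e^{-bp})$. Insert this into Balakrishnan's formula [19, §2.6],
$$L^{-\sigma}f-L_p^{-\sigma}f_p=\frac{\sin\pi\sigma}{\pi}\int_0^\infty z^{-\sigma}(\varphi_z-\varphi_{z,p})\,dz.$$
Since $\int_0^\infty z^{-\sigma}\kappa^{\sigma-2}\,dz<\infty$, the theorem follows. ∎
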